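\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\avg}{\operatorname{avg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{On multilinear smoothing for analytic maps of arbitrary rank, and the rigidity of approximate abelian relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\phi_1,\ldots,\phi_d$ be real analytic submersions from an open subset of $\RR^D$ to Euclidean spaces of arbitrary dimensions. We prove that the form $\int\eta\prod_j f_j\circ\phi_j$ obeys a smoothing inequality with a power gain if and only if the equation $\sum_jF_j\circ\phi_j=0$ has no nonconstant local solution. There is no restriction on the number of factors or on the ranks of the maps, and no transversality is assumed. In the plane, Christ proved this for three scalar maps, and for four scalar maps under auxiliary hypotheses that he conjectured to be unnecessary.

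The main step is a rigidity theorem. If bounded one-forms $u_j$ nearly satisfy $\sum_j\phi_j^*u_j=0$ on a set of subpolynomially small measure, then on a comparably large set they are close to an exact analytic solution.
\end{abstract}

\section{Introduction}
This paper concerns two questions. (1) When does a product of rough functions $f_j\circ\phi_j$ have small integral as soon as one of the $f_j$ oscillates rapidly? (2) Must a rough approximate solution of a linear functional equation, valid only on a sparse set, come from an exact solution? We will answer the second question for the equation satisfied by the local frequencies of the $f_j$, and use this to answer the first.

\subsection{Multilinear smoothing}
Let $U\subset\RR^D$ be connected and open, and let $\phi_j\colon U\to\RR^{k_j}$, $j=1,\ldots,d$, be real analytic submersions, with $k_j\geq1$. Define
\[
\Lambda_\eta(f_1,\ldots,f_d)=\int\eta(p)\prod_{j=1}^d f_j(\phi_j(p))\,dp .
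\]
\begin{defn}
A \emph{resonance} is a tuple of analytic functions $F_j$, not all constant, with $\sum_jF_j\circ\phi_j=0$ on some ball in $U$. The family $(\phi_j)$ is \emph{nonresonant} if it has no resonance.
\end{defn}
A resonance prevents smoothing: the functions $e^{i\lambda F_j}$ oscillate, but their product does not. The problem is whether this is the only obstruction.

For two factors, this belongs to the theory of Radon transforms \cite{CNSW}. For three scalar maps in the plane, Joly, M\'etivier, and Rauch \cite{JMR} proved weak continuity of the product. Bourgain \cite{Bo} obtained a power gain in a special case, and Christ \cite{C1} (see also \cite{CZ}) did so for analytic maps. The strongest general result with more factors is the following \cite{C2,C3}.

\begin{thm}[Christ]\label{christThm}
Let $D=2$, $d=4$, and $k_j=1$. Suppose that $(\phi_j)$ is nonresonant, that the gradients are pairwise independent at every point, and that the three auxiliary hypotheses of \cite{C2} hold. Then for $\eta\in C_c^\infty(U)$ and $p>2$ there is $s>0$ so that $|\Lambda_\eta(f)|\leq C\prod_j\Vert f_j\Vert_{W^{p,-s}}$.
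\end{thm}

Christ conjectured that the auxiliary hypotheses and the pointwise transversality can be dropped. In \cite[\S1]{C3} he proposed extending the underlying sublevel set estimate to arbitrary $D$, $d$, and $k_j$. Smoothing inequalities are also known for various translation invariant averages along curves; see \cite{CDR,HL,KMPWW,BK,GLZ,DFR}. Our main result settles the smoothing problem for all $D$, $d$, and $k_j$.

\begin{thm}\label{mainThm}
The following are equivalent.
\begin{itemize}
\item[(i)] The family $(\phi_j)$ is nonresonant.
\item[(ii)] For each compact $U_0\subset U$ there are $C,c>0$ so that the following holds. If $\eta$ is supported in $U_0$, if $\lambda\geq1$, and if at least one $\widehat{f_j}$ vanishes on $\{|\xi|\leq\lambda\}$, then
\begin{equation}\label{smoothing}
|\Lambda_\eta(f_1,\ldots,f_d)|\leq C\lambda^{-c}\Vert\eta\Vert_{C^1}\prod_j\Vert f_j\Vert_\infty .
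\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Interpolating \eqref{smoothing} with H\"older's inequality gives $|\Lambda_\eta(f)|\leq C\prod_j\Vert f_j\Vert_{W^{p,-s}}$ for each $p>d$ and some $s>0$. For transverse scalar maps in the plane the range is $p>2$, as in \cite{C2}. We do not compute $c$. Some of the papers cited above prove smoothing in selected directions for resonant families, and Theorem \ref{mainThm} does not contain those results.
\end{rem}

For translation invariant averages the hypothesis is explicit.

\begin{cor}\label{curvesCor}
Let $\gamma_0=0$, and let $\gamma_1,\ldots,\gamma_m$ be analytic maps from a connected open subset of $\RR^r$ to $\RR^n$. The maps $\phi_j(x,t)=x+\gamma_j(t)$ satisfy \eqref{smoothing} if and only if both of the following hold.
\begin{itemize}
\item[(a)] The $mn$ components of $\gamma_1,\ldots,\gamma_m$ are linearly independent modulo constants.
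\item[(b)] For each $\xi\in\mathbb{C}^n\setminus\{0\}$, the functions $e^{\xi\cdot\gamma_0},\ldots,e^{\xi\cdot\gamma_m}$ are linearly independent.
\end{itemize}
\end{cor}

\subsection{Approximate abelian relations: the role of curvature}
Three transverse scalar maps in the plane are nonresonant precisely when their Blaschke curvature does not vanish identically. Raz and Zahl \cite{RZ} showed that this curvature is incompatible with approximate additive structure: a non-concentrated planar set cannot have three images that are all nearly as small as possible. The mechanism is that the maps are linear at small scales, that curvature forces the linear models to vary, and that the sum-product phenomenon prevents one rough additive structure from fitting all of these models. We will apply this principle to the graphs of the local frequencies of the functions $f_j$.

For $u_j\colon\RR^{k_j}\to\RR^{k_j}$, write $\phi_j^*u_j=d\phi_j^T\,(u_j\circ\phi_j)$. A \emph{relation} is a tuple $\omega$ of analytic one-forms with $\sum_j\phi_j^*\omega_j=0$ on a ball. Closed relations are the abelian relations of web geometry, and they are the differentials of resonances. When $k_j>1$ a relation need not be closed.

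\begin{thm}\label{rigidityThm}
Let $(\phi_j)$ be nonresonant and let $U_0\subset U$ be compact. There is $c>0$ so that for all $\nu,\theta>0$ there is $\tau>0$ for which the following holds when $\eps$ is small. Let $|u_j|\leq1$, and suppose $u_j$ is constant on the dyadic cubes of some side length at least $\eps^\nu$. Suppose that $|\sum_j\phi_j^*u_j|\leq\eps$ on a set $E\subset U_0$ with $|E|\geq\eps^\tau$. Then there is a relation $\omega$ so that
\[
|(u_j-\omega_j)\circ\phi_j|\leq\eps^c,\qquad j=1,\ldots,d,
\]
on a subset of $E$ of measure at least $\eps^\theta$.
\end{thm}

\subsection{Proof ideas}
The two theorems are proved together, by induction on $d$. As in \cite{C2}, we show that a large form has factors with well-defined local frequencies, and that these frequencies form an approximate relation. We replace factors by dual functions, as in Peluse's degree lowering \cite{P}. Theorem \ref{rigidityThm} identifies the frequencies with an exact relation $A$. We subtract $A$ and repeat, until the frequencies are known to precision about $\lambda^{1/2}$. Nonresonance says that $A$ is not closed, and this contradicts the uncertainty principle.

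To prove Theorem \ref{rigidityThm}, we study the iterated differences of $u_j$ at the finest scales where they are visible. These are approximately additive in each increment, but they need not be real linear. For example, $u_j$ could be a sum of sawtooth functions at many scales. No structure theorem with polynomial bounds is needed. We work modulo functions that omit a variable, up to a small amount of side information, and in this quotient exact algebra is possible. (Manners \cite{M} carried out multilinear algebra with polynomial losses in a different way.)

The failure of real linearity is measured by commutators with dilations. If an increment failed to commute with dilations, then the variation of the linear models of the $\phi_j$ would produce a formal resonance. This argument breaks down only in the presence of approximate derivations of $\RR$. A sum-product estimate excludes them. It plays the role of the projection theorem in \cite{RZ}, and we prove it directly.

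\subsection{Structure of the paper}
Section \ref{geomSec} contains the geometry of nonresonant families. Section \ref{calcSec} sets up the calculus of multi-additive functions, and Section \ref{sumProdSec} proves the sum-product estimate. In Section \ref{diffSec} we attach multi-additive functions to an approximate relation. Section \ref{rigiditySec} deduces Theorem \ref{rigidityThm} for $d$ maps from Theorem \ref{mainThm} for $d-1$ maps. Section \ref{smoothSec} completes the induction.

\subsection{Notation}
Write $e(t)=e^{2\pi it}$. We argue by contradiction, so our objects depend on a parameter $N\to\infty$, and limits are taken along a fixed nonprincipal ultrafilter. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq N^{o(1)}Y$. The letters $C,c$ denote positive constants independent of $N$. Let $\cO$ be the ring of real numbers that are $O(1)$. Its units are the elements with $|s|\gtrsim1$. An estimate that holds for every choice of an $N$-dependent parameter holds uniformly in that parameter, as one sees by making a nearly worst choice.

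A set is \emph{large} if its measure is $\gtrsim1$. An exceptional set is \emph{avoidable} if, by adjusting implicit constants, its measure can be made smaller than any given quantity $\gtrsim1$. To \emph{shrink} a large set is to replace it by a large subset.

If $g\not\equiv0$ is analytic near a compact box, then $|\{|g|\leq t\}|\leq Ct^c$. A point is \emph{generic} if finitely many such functions, determined by the context, have size $\gtrsim1$ there. Non-generic points are avoidable. The same holds uniformly for an analytic family of functions with $\sup|g|\gtrsim1$; see \cite[\S4]{C3}. At a generic point, a meromorphic matrix has its generic rank, and its nonzero singular values are $\gtrsim1$ and $\lesssim1$.

\section{Chains of fibers and exact relations}\label{geomSec}
Suppose $d\geq2$ and $(\phi_j)$ is nonresonant. By a partition of unity we work in a small box, on which each $\phi_j$ is a coordinate projection in some analytic chart.

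A \emph{chain} with labels $j_1,\ldots,j_l$, where consecutive labels are distinct, is a sequence $p_0,\ldots,p_l$ with $\phi_{j_s}(p_s)=\phi_{j_s}(p_{s-1})$. Chains are parameterized by $p_0$ and by the displacements along the fibers. Let $T_l$ be the space of variations of $p_l$ with $p_0$ fixed. Thus
\begin{equation}\label{Tl}
T_0=0,\qquad T_s=d\phi_{j_s}(p_s)^{-1}\big(d\phi_{j_s}(p_{s-1})T_{s-1}\big).
\end{equation}

\begin{lem}\label{chainLem}
For a generic chain of length $2D$ we have $T_{2D}=\RR^D$.
\end{lem}
\begin{proof}
If $i\neq j$, then the vector fields tangent to the fibers of $\phi_i$ or $\phi_j$, together with their brackets, span $\RR^D$ at generic points. Otherwise the Frobenius theorem would give a nonconstant function that is constant on both families of fibers, and hence a resonance.

The generic dimension of $T_l$ is nondecreasing in $l$. Suppose it is the same for $l$ and $l+2$. Near a generic chain, the endpoints $p_l$ with $p_0$ fixed form a submanifold. Taking the next two displacements to be zero, we see that the fibers of $\phi_{j_{l+1}}$ and $\phi_{j_{l+2}}$ are tangent to it. So are the brackets, and hence $T_l=\RR^D$.
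\end{proof}

The next lemma converts our equation into one where every term is transverse to a chosen term. Put $M=(d-1)^{2D+1}$.

\begin{lem}\label{treeLem}
Fix $j$. There are a box $X$ with coordinates $x=(p,\tau)$, analytic matrices $a_l$, and analytic maps $\psi_l=\phi_{j_l}\circ\pi_l$, $0\leq l\leq M$, with $j_0=j$ and $\pi_0(x)=p$, so that the following hold.
\begin{itemize}
\item[(a)] For $l\geq1$, the map $(\psi_0,\psi_l)$ is a submersion at generic points.
\item[(b)] If $\sum_i\phi_i^*u_i=O(\eps)$ on a large set $E$, then there is a large set $\cE\subset X$ with $\pi_l(\cE)\subset E$ for all $l$, on which
\begin{equation}\label{rooted}
u_j(\psi_0)=\sum_{l=1}^Ma_l\,u_{j_l}(\psi_l)+O(\eps).
\end{equation}
\end{itemize}
\end{lem}
\begin{proof}
Since $d\phi_j^T$ is injective, the equation at $p$ expresses $u_j(\phi_j(p))$ in terms of the values $u_i(\phi_i(p))$ with $i\neq j$. For each such $i$, choose a new point on the $\phi_i$-fiber of $p$, and use the equation there to express $u_i$ in terms of the other functions. Continue to depth $2D$, and let $\tau$ list the displacements. Each final term is joined to $p$ by a chain, so Lemma \ref{chainLem} gives (a).

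For (b), let $E_0=E$, and let $E_{s+1}$ consist of the points of $E_s$ all of whose $d$ fibers meet $E_s$ in a large set. We can arrange that $|E_{s+1}|\geq|E_s|/2$. Choose the points at depth $s$ in $E_{2D-s}$.
\end{proof}

\begin{lem}\label{jetLem}
\begin{itemize}
\item[(a)] For each $m$ there is $r$ so that the following holds at generic $p$. The derivatives of orders $1,\ldots,m$ of arbitrary functions $F_j$ at $\phi_j(p)$ are linear combinations, with coefficients in $\cO$, of the derivatives of orders $1,\ldots,r$ of $\sum_jF_j\circ\phi_j$ at $p$.
\item[(b)] There are $m_0$ and $r_0$ so that the following holds. Each generic $p_0$ is the center of a ball $B$ of radius $\gtrsim1$ on which the relations form a space $\mathcal V$ of dimension at most $C$. Let $\Vert\omega\Vert_j$ be the size of the $m_0$-jet of $\omega_j$ at $\phi_j(p_0)$, and let $\Vert\omega\Vert=\sum_j\Vert\omega\Vert_j$. On $\phi_j(B)$, each derivative of $\omega_j$ is $O(\Vert\omega\Vert_j)$, and the $m_0$-jet of $\omega_j$ has size $\gtrsim\Vert\omega\Vert_j$. If a tuple of $r_0$-jets at a generic $p\in B$ satisfies $\sum_j\phi_j^*\omega_j=0$ to order $r_0$ with errors $O(\sigma)$, then its $m_0$-jet is within $O(\sigma)$ of that of an element of $\mathcal V$.
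\item[(c)] Let $\omega\in\mathcal V$. For $i\neq i'$ we have $\Vert\omega\Vert\lesssim\sum_{j\neq i,i'}\Vert\omega\Vert_j$. Outside an avoidable subset of $B$ we have $\sum_j|\omega_j\circ\phi_j|\gtrsim\Vert\omega\Vert$. There are $i\neq j$ so that, outside an avoidable subset of $B$, the restriction of $d\omega_j$ to $d\phi_j(\ker d\phi_i)\times\RR^{k_j}$ has norm $\gtrsim\Vert\omega\Vert$.
\end{itemize}
\end{lem}
\begin{proof}
\textbf{Formal solutions.} We first show that, at points outside a proper analytic set, each component $\omega_j$ of a formal power series solution is determined by its own jet of some fixed order $m_0$. Near $\tau=0$, the identity \eqref{rooted} holds for $\omega$ with no error. Fix a coordinate direction $\alpha$. By Lemma \ref{treeLem}(a) there are meromorphic vector fields $Y_l$ with $d\psi_l(Y_l)=0$ and $d\psi_0(Y_l)=e_\alpha$.

A finite sum $\sum_\beta c_\beta\,(\partial^\beta\omega_{j_l})(\psi_l)$ is annihilated by a monic polynomial in $Y_l$ with meromorphic coefficients. Indeed, $Y_l$ acts only on the vector $(c_\beta)$, whose successive derivatives are eventually linearly dependent. Remove the terms on the right of \eqref{rooted} one at a time in this way. Each $Y_l$ acts on functions of $\psi_0$ as $\partial_\alpha$. After clearing denominators and taking a suitable Taylor coefficient in $\tau$, we obtain
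\[
\sum_{s\leq s_0}c_s(p)\,(\partial_\alpha^s\omega_j)(\phi_j(p))=0,\qquad c_{s_0}\not\equiv0 .
\]
The claim follows wherever the leading coefficients for all $\alpha$ are nonzero.

\textbf{A flat connection.} The following construction is standard for planar webs \cite{H}. Work over the field of meromorphic functions of $p$. The $r$-jets that solve the equation to order $r$ form a vector space, and its image in the $m$-jets stabilizes as $r\to\infty$. The inverse limit of the stable images is the space of formal solutions $J=(J_j^{(m)})$. It is finite dimensional by the claim, applied at a point where all of the matrices involved have generic rank.

Differentiating the equations shows that
\[
(\nabla_vJ)_j^{(m)}=\partial_vJ_j^{(m)}-J_j^{(m+1)}(d\phi_j(v),\cdot)
\]
is again a formal solution. The operators $\nabla_v$ commute. Thus $\nabla$ is a flat meromorphic connection, and its flat sections are the jets of relations. Near a generic point its coefficients and their derivatives are $O(1)$, so we can integrate it on a ball of radius $\gtrsim1$. The remaining statements in (b) hold because all ranks are generic.

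A closed relation is the differential of a solution of $\sum_jF_j\circ\phi_j=0$, so it vanishes. Hence the formal solutions of the latter equation are constant, and (a) follows by stabilization.

\textbf{Proof of (c).} Suppose only $\omega_i$ and $\omega_{i'}$ are nonzero. Then $\phi_i^*\omega_i$ takes the same value on the variations of the two ends of any chain with lab els in $\{i,i'\}$. By Lemma \ref{chainLem}, $\omega=0$. This gives the first statement.

Next suppose that all of the restrictions in the last statement vanish identically. The closed form $\phi_j^*d\omega_j$ is then annihilated by $\ker d\phi_i$ and $\ker d\phi_j$, and hence by their brackets. Thus $\omega$ is closed, so $\omega=0$. Consequently each of the last two statements concerns a quantity with some derivative of bounded order that is $\gtrsim\Vert\omega\Vert$ at $p_0$, and hence on $B$ if $B$ is small enough. The usual sublevel set estimate finishes the proof.
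\end{proof}

Note that finite dimensionality only used the nonresonance of each pair of maps.

\begin{proof}[Proof of Corollary \ref{curvesCor}, assuming Theorem \ref{mainThm}]
If (a) or (b) fails, then there is a linear or exponential resonance. Suppose both hold. By (a), each pair of maps is nonresonant. Thus the germs of complex solutions of $\sum_jF_j\circ\phi_j=0$ at a generic point form a finite dimensional space, on which the derivatives in $x$ act and commute. A nonzero joint eigenvalue would contradict (b). Hence all solutions are polynomial. Differentiating a nonconstant solution until it has degree one would contradict (a).
\end{proof}

\section{Approximately multi-additive functions}\label{calcSec}
In this section we consider real functions $V(x_1,\ldots,x_m)$ of vector variables, which we call \emph{slots}. All properties are required to hold on every box of radius $O(1)$.

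\begin{defn}
We say $V$ is \emph{degenerate} on a set $S$ if
\[
V(x)=\sum_{a=1}^mR_a(x_{-a},\iota(x))+O(1),\qquad x\in S.
\]
Here $x_{-a}$ omits the slot $x_a$, the \emph{index} $\iota$ takes $O(1)$ values, and $R_a$ and $\iota$ are otherwise arbitrary. We write $V\equiv V'$ if $V-V'$ is degenerate everywhere.

We say $V$ is \emph{multi-additive} if for each $a$ the function $V(x_a+x_a')-V(x_a)-V(x_a')$ is degenerate, where $(x_a,x_a')$ is regarded as a single slot.
\end{defn}

Sums of degenerate functions are degenerate. Degeneracy is preserved if each slot is replaced by a function, of size $O(1)$, of its own group of new slots, the groups being nonempty and disjoint.

We say $V$ is \emph{tame} if it is piecewise polynomial with coefficients at most $N^C$, where the pieces are cut out by $N^C$ polynomials and all degrees are at most $C$. By \cite{W}, a large sublevel set of a tame function contains a large union of cubes of side $N^{-C}$. We will often use the following \emph{hitting principle}: given $N^C$ large subsets of a box, there is a set of $O(1)$ points that meets all of them. A random set will do.

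Let $\cM$ be the space of tame multi-additive functions of given slots, modulo $\equiv$. For $s\in\cO$, let $\tau_a(s)$ be the operator that multiplies the slot $x_a$ by $s$. The maps $\tau_a$ are commuting ring homomorphisms from $\cO$ to the endomorphisms of $\cM$. Let $I_{ab}$ be the ideal generated by the \emph{commutators} $\tau_a(s)-\tau_b(s)$, $s\in\cO$. An element of $\cM$ vanishes if and only if it vanishes whenever each slot is restricted to a coordinate axis.

Let $\square V(x,x')$ be the alternating sum of $V$ over the $2^m$ corners of the box determined by $x$ and $x'$.

\begin{lem}\label{boxLem}
\begin{itemize}
\item[(a)] If a measurable function $V$ is degenerate on a large set, then $\square V=O(1)$ on a large set of boxes.
\item[(b)] If $V\in\cM$ is degenerate on a large set, then $V\equiv0$.
\end{itemize}
\end{lem}
\begin{proof}
By Cauchy--Schwarz, a set of density $\beta$ contains all corners of a fraction at least $\beta^{2^m}$ of the boxes. Apply this to a level set of $\iota$; the terms $R_a$ cancel. (Measurability of $\iota$ is not needed, since we can count in a random finite grid.) This proves (a).

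For (b), fix $x'$ so that $S=\{x\colon\square V(x,x')=O(1)\}$ is large. Then $V$ is degenerate on $S$. By tameness and the hitting principle, there is a set of $O(1)$ vectors $r$ so that every $x$ has some $x+r\in S$. Add $r$ to the index. Multi-additivity gives $V(x)\equiv V(x+r)\equiv0$.
\end{proof}

In particular, a multilinear form is degenerate only if its coefficients are $O(1)$. Similarly, if $V\in\cM$ and $tV(x)\equiv0$ as a function of $(t,x)$, then $V\equiv0$.

\begin{lem}\label{mergeLem}
Let $V\in\cM$.
\begin{itemize}
\item[(a)] If the first slot is scalar and $V(tt',z)\equiv0$ as a function of $(t,t',z)$, then $V\equiv0$.
\item[(b)] If $\tau_a(s)V\equiv sV$ for all $a$ and $s$, then $V$ is equivalent to a multilinear form.
\end{itemize}
\end{lem}
\begin{proof}
(a) By Lemma \ref{boxLem}(a), we can fix $t_1',t_2'$ whose difference is a unit, so that $V(tt_1',z)-V(tt_2',z)$ is degenerate on a large set of $(t,z)$. This function is equivalent to $\tau_1(t_1'-t_2')V$. Now apply Lemma \ref{boxLem}(b).

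(b) We can suppose the slots are scalar. For each $s\in[1,2]^m$, the function $V(s_1x_1,\ldots,s_mx_m)-s_1\cdots s_mV(x)$ is degenerate in $x$, so its box sums are $O(1)$ on a large set. Fix one box, whose edges $\delta_a$ are units, that works for a large set of $s$. By multi-additivity, there is a number $\kappa$ so that $V(s_1\delta_1,\ldots,s_m\delta_m)-\kappa s_1\cdots s_m$ is degenerate on a large set of $s$. Apply Lemma \ref{boxLem}(b) and rescale.
\end{proof}

\section{A sum-product estimate for commutators}\label{sumProdSec}
If $\partial$ is a nonzero derivation of $\RR$, then $\partial(x)h$ is bi-additive, its first commutators are nonzero, and its second commutators vanish. In this section we will show that tame functions cannot imitate this example.

\begin{prop}\label{reducedProp}
If $V\in\cM$ and $I_{ab}^2V=0$, then $I_{ab}V=0$. Consequently, whether a product of ideals $I_{ab}$ annihilates $V$ does not depend on the multiplicities of its factors.
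\end{prop}

\begin{proof}
We will use the following observation twice.

\emph{A subring of $\cO$ that contains a large set $\mathcal T\subset[0,2]$, and is closed under inverting units, equals $\cO$.} Indeed, let $s\in\cO$. By Cauchy--Schwarz, there is a large set of solutions to $t_1-t_2=s(t_3-t_4)$ in $\mathcal T$. For one of them, $t_3-t_4$ is a unit.

We can suppose that all slots are scalar. Write $V=V(x,h,z)$, where $x,h$ are the two slots in question, and let $D_s$ be the commutator in these slots.

\medskip\noindent\textbf{Passing to frequencies.}
Let $s,s'\in[1,2]$, and put
\[
(\alpha_i,\beta_i,\epsilon_i)_{i=1}^4=(ss',1,+),\ (s,s',-),\ (s',s,-),\ (1,ss',+).
\]
Since $D_sD_{s'}V\equiv0$, the function $\sum_i\epsilon_iV\big((\alpha_ix,\beta_ih)+y^{(i)},z\big)$ is degenerate in $(x,h,z)$ for all $y^{(i)}\in[0,1]^2$. Let $\tilde V(x,h)$ be the alternating sum of $V$ over a box $(z,z')$ in the remaining slots. Let $\Delta_a\Delta_b$ denote the mixed difference in $(x,h)$. By Lemma \ref{boxLem}(a), there is $R=O(1)$ so that
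\begin{equation}\label{fourTerm}
\Big|\sum_i\epsilon_i\Delta_{\alpha_ia}\Delta_{\beta_ib}\tilde V(y^{(i)})\Big|\leq R/2
\end{equation}
for a large set of $(z,z',s,s',a,b)$ and of independent base points $y^{(i)}\in[0,5]^2$.

Let $\theta$ be a random variable with $\mathbb E\,e(\theta t)=\max(0,1-|t|/R)$. Define $g=e(\theta\tilde V)1_{[-10,10]^2}$ and
\[
m_a(\zeta)=\int\Big|\int g(y_1+a,y_2)\overline{g(y_1,y_2)}\,e(-\zeta y_2)\,dy_2\Big|^2dy_1 .
\]
Both $m_a$ and $\int m_a$ are bounded. The function $\int e(\zeta b)m_a(\zeta)\,d\zeta$ is the integral of the multiplicative mixed difference of $g$ with increments $(a,b)$. Average \eqref{fourTerm} in $\theta$, and integrate in $b$ against a Fej\'er kernel. For a large set of $(\theta,z,z')$, we obtain
\begin{equation}\label{freqProb}
\int 1\Big(\Big|\sum_i\epsilon_i\beta_i\zeta_i\Big|\leq1\Big)\prod_{i=1}^4m_{\alpha_ia}(\zeta_i)\,d\zeta\,da\,ds\,ds'\gtrsim1 .
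\end{equation}
Fix such a triple, with $\theta=O(1)$.

Call a unit interval \emph{heavy} for $a$ if its $m_a$-mass is $\gtrsim1$. Any three of the $\zeta_i$ confine the fourth to a bounded number of unit intervals. Thus the light intervals can be discarded from \eqref{freqProb}, and there are only $O(1)$ heavy ones for each $a$. By pigeonholing, there are functions $\zeta,\zeta_2,\zeta_3,\zeta_4$ that select heavy intervals, so that
\begin{equation}\label{freqEq}
\zeta(ss'a)-s'\zeta_2(sa)-s\zeta_3(s'a)+ss'\zeta_4(a)=O(1)
\end{equation}
for a large set of $(a,s,s')$. Since $V$ is tame, we can take these functions to be bounded by $N^C$ and constant on intervals of length $N^{-C}$. Let $S$ be the large set of values of $ss'a$ that occur in \eqref{freqEq} for a large set of $(s,s')$.

\medskip\noindent\textbf{The frequency function is additive.}
We use an argument of Gowers \cite[\S6]{G}. After moving $\zeta(a)$ within its interval, we have $\int_Sm_a(\zeta(a))\,da\gtrsim1$. Expand the square, and call the difference of the two $y_2$ variables $b$. For fixed $(y_2,b)$, the result has the form
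\[
\iint G(y_1+a)\overline{G(y_1)}\,1_S(a)e(-\zeta(a)b)\,dy_1\,da,\qquad|G|\leq1.
\]
Hence $1_Se(-\zeta b)$ has $U^2$ norm $\gtrsim1$ for a large set of $b$. Averaging in $b$, we find a large set of quadruples $a_1+a_2=a_3+a_4$ in $S$ on which $\zeta$ is additive up to $O(1)$.

Discretize the graph of $\zeta$ at scale $N^{-C}\times1$, and apply the Balog--Szemer\'edi--Gowers and Pl\"unnecke theorems \cite{TV}. After shrinking $S$, the following holds: when $a_1+a_2-a_3$ is given and $a_i\in S$, the quantity $\zeta(a_1)+\zeta(a_2)-\zeta(a_3)$ lies in $O(1)$ unit intervals. Using the hitting principle, define $Z(a)=\zeta(a+r(a))$, where $a+r(a)\in S$ and $r$ takes $O(1)$ values. Then $Z$ is a tame additive function of one slot, and $Z-\zeta$ is degenerate on $S$. Equation \eqref{freqEq} still holds on a large set with $ss'a\in S$.

\medskip\noindent\textbf{The frequency function commutes with dilations.}
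Fix a suitable unit $a$ in \eqref{freqEq} and write $v=s'a$. For a large set of $(s,v)$ we have $\zeta(sv)-s\zeta_3(v)=\kappa(s)v+O(1)$, where $\kappa(s)$ does not depend on $v$. Compare two values of $s$ with the same $v$ to eliminate $\zeta_3$. We obtain a large set $\mathcal T\subset[1/2,2]$ so that for each $t\in\mathcal T$,
\begin{equation}\label{derivation}
\zeta(ta)-t\zeta(a)=\partial(t)\,a+O(1)
\end{equation}
for some number $\partial(t)$ and a large set of $a$ with $a,ta\in S$. By Lemma \ref{boxLem}(b), $Z(ta)-tZ(a)\equiv\partial(t)a$.

The set of $t$ for which $Z(ta)-tZ(a)$ is equivalent to a linear function is a subring of $\cO$ that is closed under inverting units. Hence it is all of $\cO$. The slope $\partial(t)$ is determined up to $O(1)$, and it is bounded by $N^C$. Therefore
\[
\partial(t+t')=\partial(t)+\partial(t')+O(1),\qquad\partial(1)=O(1),
\]
uniformly for $t,t'\in[0,1]$. We now use Hyers's doubling argument \cite{Hy}. Since $2\partial(t)=\partial(2t\bmod1)+O(1)$, we have $2\sup_{[0,1]}|\partial|\leq\sup_{[0,1]}|\partial|+O(1)$. Thus $\partial=O(1)$, and the left side of \eqref{derivation} is $O(1)$.

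\medskip\noindent\textbf{Returning to $V$.}
We have shown that
\[
\int1(|\zeta-t\zeta'|\lesssim1)\,m_{ta}(\zeta)m_a(\zeta')\,d\zeta\,d\zeta'\,da\,dt\gtrsim1
\]
for a large set of $(\theta,z,z')$. The integral is nonnegative for all other values. Reversing the first step, we find that
\[
\Delta_{ta}\Delta_b\tilde V(y)-\Delta_a\Delta_{tb}\tilde V(y')=O(1)
\]
on a large set. For each $t$ in a large set, fix suitable $y,y',z'$. The left side is equivalent to $\pm D_tV(a,b,z)$, so $D_tV\equiv0$ by Lemma \ref{boxLem}(b). The set of such $t$ is again a subring that is closed under inverting units, so it is $\cO$.

For the last statement of the proposition, apply the first to the images of $V$ under the other factors.
\end{proof}

\section{Differences of an approximate relation}\label{diffSec}
In this section and the next, $d\geq2$, $\sigma$ is a dyadic number comparable to a fixed negative power of $N$, and $P$ is a large integer. We suppose that $u_j=O(1)$, that $u_j$ is constant on dyadic cubes of side $\sigma^\nu$ for some integer $\nu$, and that
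\begin{equation}\label{approxRel}
\sum_j\phi_j^*u_j=O(\sigma^P)\quad\text{on a large set }E.
\end{equation}
We regard $u_j$ as a function on the lattice $\sigma^\nu\ZZ^{k_j}$. Rounding the terms of a sum changes the sum by a bounded number of lattice steps. This change can be added to the index, so we will pass freely between real and lattice increments.

Fix an integer $q\geq1$. A \emph{cell} is a dyadic cube of side $\sigma^q$, and $G_j$ will denote a set of lattice cubes that contains $\phi_j(E)$. After shrinking $E$, we can suppose for any given $j$ that $E$ has large relative measure over each lattice cube of $G_j$. We can then replace $G_j$ by any large subset, and shrink $E$ accordingly.

\subsection{Flat types}
A \emph{type} is a tuple $\bw=(w_0;w_1,\ldots,w_m)$ of nonnegative integers with $w_1,\ldots,w_m\geq q$. Its \emph{weight} is $\sum_{a\geq0}w_a$. We say $\bw$ is \emph{flat} on $G_j$ if the function
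\[
\sigma^{w_0-P}u_j\Big(y+\sum_{a=1}^m\sigma^{w_a}x_a\Big)
\]
is degenerate in $(x_1,\ldots,x_m)$ on the set where the argument lies in $G_j$, uniformly in $y$. Flatness persists if we increase an entry or add an entry.

A \emph{$\bw$-cube} with base $z$ consists of the points $z+\sum_{a\in F}h_a$, $F\subset\{1,\ldots,m\}$, where $|h_a|\leq\sigma^{w_a}$. It \emph{vanishes} if the alternating sum of $u_j$ over it is $O(\sigma^{P-w_0})$.

Suppose that a large fraction of the $\bw$-cubes based at each point of $G_j$ vanish. Let $z=y+\sum h_a\in G_j$ with $h_a=O(\sigma^{w_a})$. By the hitting principle there is $r$, from a fixed set of size $O(1)$, so that the cube with vertices
\begin{equation}\label{cubeVertices}
y+\sum_{a\in F}h_a-\sum_{a\notin F}r_a
\end{equation}
vanishes. Every vertex other than $z$ omits some $h_a$, so $\bw$ is flat. The next lemma is a converse.

\begin{lem}\label{pruneLem}
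Suppose that finitely many types are flat on $G_j$.
\begin{itemize}
\item[(a)] If $G'\subset G_j$ has large density in a cell, then $G'$ contains a large fraction of vanishing cubes of each type.
\item[(b)] After removing an avoidable set from $G_j$, the following holds for each type. Every $z\in G_j$ is the base of a large fraction of cubes that vanish and lie in $G_j$, in the cell of $z$. In particular, the cube \eqref{cubeVertices} can be chosen to have these properties.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) follows from the proof of Lemma \ref{boxLem}(a), averaged over $y$. It gives a fraction $\gtrsim\beta^C$ if $G'$ has density $\beta$.

For (b), repeatedly remove from the cell any lattice point at which the fraction of such cubes, of some type, is less than $t$. Suppose the points removed on account of one type have density $\beta$. Apply (a) to these points, and count each cube at the first of its vertices to be removed. This gives $\beta^C\lesssim t$.
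\end{proof}

\begin{lem}\label{finiteLem}
After shrinking $E$, there is an integer $n$, independent of $N$, so that all types of weight greater than $n$ are flat on every $G_j$.
\end{lem}
\begin{proof}
A type is flat if $w_0\geq P$, or if some $w_a>\nu$ with $a\geq1$. It therefore suffices to show that for each $w\geq q$, the type $(0;w,\ldots,w)$ is flat when it has sufficiently many entries. We use downward induction on $w$. Suppose that $(0;2w,\ldots,2w)$, with $m'$ entries $2w$, is flat for all $j$, and apply Lemma \ref{pruneLem}(b) to it.

Fix $j$, and consider \eqref{rooted} in coordinates where $\psi_0$ is linear. At a generic $x$, choose linear maps $R_l=O(1)$ with $d\psi_0R_l=\mathrm{id}$ and $d\psi_lR_l=0$. Take $m$ variables $v_i\in\RR^{k_j}$, divided equally among the indices $l=1,\ldots,M$, and write $l(i)$ for the index assigned to $v_i$. For a large set of $(x,v)$, the point
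\[
x'=x+\sigma^w\sum_iR_{l(i)}v_i
\]
lies in $\cE$. Note that $\psi_0(x')=\psi_0(x)+\sigma^w\sum_iv_i$.

Expand $a_l$ and $\psi_l$ to an order $D_0$, independent of $m$, beyond which the remainders are negligible. Then $\psi_l(x')=y+\sum_\beta h_\beta$, where $y$ does not depend on the $v_i$ with $l(i)=l$. Each $h_\beta$ is $O(\sigma^{2w})$ and depends on at most $D_0$ of the variables. Using \eqref{cubeVertices} repeatedly, we write $u_{j_l}(\psi_l(x'))$, up to $O(\sigma^P)$, as a sum of functions of $y$, of an index, and of fewer than $m'$ of the $h_\beta$. If $m\geq M(m'+1)D_0$, then each resulting term of $a_lu_{j_l}(\psi_l)$ omits one of the $v_i$.

Thus $\sigma^{-P}u_j(\psi_0(x)+\sigma^w\sum v_i)$ is degenerate on the set where $x'\in\cE$. Count boxes in this set, and regard one corner of each box as its base. We find a large set of $p\in E$ for which $\phi_j(p)$ is the base of a large fraction of vanishing cubes. Shrink $E$ to this set, and repeat for each $j$.
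\end{proof}

\subsection{The top differences}
From now on we only consider types with $w_0\geq q$. Suppose that $n$ is such that all of these types of weight greater than $n$ are flat. Call a weight \emph{top} if it lies in $(n-q,n]$, and \emph{low} if it is at most $n-q$. Deleting an entry from a type of top weight gives a low weight, and adding one gives a weight greater than $n$.

\begin{lem}\label{expandLem}
After shrinking $E$, for each $j$ and each cell $Q$ that meets $G_j$ there is a tame function $U=U_{j,Q}$ with the following property. Let $\bw$ be a type with at most $C$ entries, each at most $C$. Assign to $F\subset\{1,\ldots,m\}$ the weight $w_0+\sum_{a\in F}w_a$. If $h_a=O(\sigma^{w_a})$ and $y+\sum h_a\in G_j\cap Q$, then
\begin{equation}\label{expansion}
\sigma^{w_0-P}u_j\Big(y+\sum_ah_a\Big)=\sum_{F\ \mathrm{top}}\sigma^{w_0-P}U\Big(\sum_{a\in F}h_a\Big)+\sum_{F\ \mathrm{low}}R_F\big(y,(h_a)_{a\in F},\iota\big)+O(1),
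\end{equation}
where $\iota$ takes $O(1)$ values. Moreover, $U(h)=u_j(y(h)+h)$, where $y(h)+h\in G_j\cap Q$ and $y(h)$ takes $O(1)$ values for $h=O(\sigma^q)$.
\end{lem}
\begin{proof}
Let $\bw$ be a top type, and let $Q$ be a cell in which $G_j$ has large density. Join $z,z'\in G_j\cap Q$ if, for a large fraction of the increments, the alternating sums over the $\bw$-cubes based at $z$ and $z'$ differ by $O(\sigma^{P-w_0})$. The type obtained by adding the entry $q$ to $\bw$ is flat. By Lemma \ref{pruneLem}(a), this graph has large density. By \cite[Corollary 6.20]{TV}, we can replace $G_j\cap Q$ by a subset of large density, any two points of which are joined by a large fraction of the paths of length six in the original graph.

Let $z=y+\sum h_a$ and $z'=y'+\sum h_a$ lie in this subset. By the hitting principle, we can choose a path whose intermediate points are $y_s+\sum h_a$, with the $y_s$ from a set of size $O(1)$. For each edge we can choose increments $-(h_a+r_a)$ that witness it, with $r$ from a set of size $O(1)$. Summing along the path, we see that
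\begin{equation}\label{pure}
\sigma^{w_0-P}\Big(u_j\big(y+\textstyle\sum h_a\big)-u_j\big(y'+\textstyle\sum h_a\big)\Big)\ \text{is degenerate in $h$, uniformly in $y,y'$.}
\end{equation}
Arrange this for each top type and each $j$ in turn. Then apply Lemma \ref{pruneLem}(b) to the relevant types of weight greater than $n$. Discard the cells where $G_j$ is sparse, and choose $y(h)$ by the hitting principle.

We prove \eqref{expansion} by induction on $m$. It is trivial if $\bw$ is low, and it follows from \eqref{pure} if $\bw$ is top. Otherwise \eqref{cubeVertices} expresses the left side as an alternating sum over the proper subsets $F'$ of $\{1,\ldots,m\}$, to which the induction hypothesis applies. Each top set $F$ then has coefficient $-\sum_{F\subset F'\subsetneq\{1,\ldots,m\}}(-1)^{m-\#F'}=1$.
\end{proof}

For a top type $\bw$, define
\[
W_{j,Q,\bw}(x_0;x_1,\ldots,x_m)=\sigma^{w_0-P}\,x_0\cdot U_{j,Q}\Big(\sum_{a=1}^m\sigma^{w_a}x_a\Big),\qquad x_a\in\RR^{k_j}.
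\]
We call $x_0$ the \emph{outer} slot, and the others \emph{inner}. Applying \eqref{expansion} with one increment split in two shows that $W_\bw$ is multi-additive. It is symmetric under simultaneous permutations of the inner slots and their weights. If $\bw$ and $\bw+e_a$ are both top, then
\begin{equation}\label{shift}
W_{\bw+e_a}=\tau_a(\sigma)W_\bw .
\end{equation}

\begin{lem}[Chain rule]\label{chainRuleLem}
Suppose that $\sum_la_l\,u_{j_l}(\psi_l)=O(\sigma^P)$ on a large set $\cE$, where $a_l$ and $\psi_l$ are analytic and $\psi_l(\cE)\subset G_{j_l}$. Then the following holds for all $x\in\cE$ outside an avoidable set. Let $Q_l$ be the cell of $\psi_l(x)$, and let $\bw$ be a top type. As a function of $(v_0,\ldots,v_m)$,
\begin{equation}\label{chainRule}
\sum_l\sum_{S,\pi}W_{j_l,Q_l}\Big(\partial^Sa_l(x)(v_S)^Tv_0;\ \big(\partial^\beta\psi_l(x)(v_\beta)\big)_{\beta\in\pi}\Big)\equiv0 .
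\end{equation}
Here $S\subset\{1,\ldots,m\}$, $\pi$ is a partition of the complement of $S$, and $\partial^\beta$ is the derivative in the directions $v_i$, $i\in\beta$. The weight of each slot is the sum of the weights of the vectors it contains.
\end{lem}
\begin{proof}
Outside an avoidable set of $x$, the following holds for each $w\in[q,n]$: the points of $\cE$ with the same cells $Q_l$ have large density in $B(x,\sigma^w)$. Hence $x'=x+\sum\sigma^{w_i}v_i$ is such a point for a large set of $v$.

By inclusion-exclusion, $\psi_l(x')-\psi_l(x)$ is the sum, over nonempty $\beta$, of the mixed differences of $\psi_l$ in the directions $v_\beta$. Each of these is the term $\sigma^{\sum_{i\in\beta}w_i}\partial^\beta\psi_l(v_\beta)$ plus a remainder that depends only on $v_\beta$ and is smaller by a factor $\sigma^q$. Expand $a_l$ in the same way. Pair the equation at $x'$ with $\sigma^{w_0-P}v_0$, and apply \eqref{expansion} to each piece of $a_l$.

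A term that involves all of $v_1,\ldots,v_m$ has weight at least that of $\bw$. If it uses a remainder, or uses some $v_i$ twice, then its weight is greater than $n$, so it does not occur. Thus the terms other than those in \eqref{chainRule} omit a variable. The left side of \eqref{chainRule} is therefore degenerate on a large set. It is tame and multi-additive, so Lemma \ref{boxLem}(b) applies.
\end{proof}

We call the term of \eqref{chainRule} in which every vector has its own slot \emph{unmerged}, and the other terms \emph{merged}.

\section{Rigidity}\label{rigiditySec}
In this section we will prove Theorem \ref{rigidityThm}, assuming Theorem \ref{mainThm} for $d-1$ maps.

\subsection{Small increments commute with dilations}
Keep the setup of Lemma \ref{expandLem}. A \emph{colored type} consists of an index $j$, a top type $\bw$, and a partition $\cC$ of its slots into classes. Let $I_\cC$ be the product of the ideals $I_{ab}$ over all pairs of slots in different classes. The colored type is \emph{null} if $I_\cC W_{j,Q,\bw}=0$ for every cell $Q$ that meets $\phi_j(E)$. There are finitely many colored types. After shrinking $E$, we can suppose that a non-null colored type remains non-null when $E$ is shrunk further.

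We will color the vectors in \eqref{chainRule} and apply elements of $I_\cC$ to that identity. Scalars pass from a vector to the slot that contains it. Thus a term that merges two colors is annihilated. A term that merges vectors only within classes is annihilated if the resulting colored type is null.

\begin{lem}\label{fewLem}
Suppose that $(j,\bw,\cC)$ is not null, but that for all indices, every colored type obtained by merging slots within classes is null. Then $\bw$ has at most $M$ inner slots.
\end{lem}
\begin{proof}
Suppose not. Apply Lemma \ref{chainRuleLem} to \eqref{rooted} at a generic point, and apply $I_\cC$. Only the unmerged terms remain. Substitute $v_i=R_{l(i)}x_i$, with $R_l$ as in the proof of Lemma \ref{finiteLem}, where $l(i)$ takes every value in $\{1,\ldots,M\}$. For $l\geq1$, the $l$-th term no longer depends on some $x_i$. Hence $I_\cC W_{j,Q,\bw}=0$ for the cell $Q$ of $\phi_j(p)$, for a large set of $p\in E$. This is a contradiction.
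\end{proof}

\begin{lem}\label{splitLem}
Let $a,b$ lie in the same class $S$ of $\cC$, and suppose $I_{ab}I_\cC V\neq0$. Then $S$ can be split into two classes, separating $a$ from $b$, so that the new coloring $\cC'$ satisfies $I_{\cC'}V\neq0$.
\end{lem}
\begin{proof}
We assign the slots of $S$ one at a time. Suppose we have disjoint sets $S_a\ni a$ and $S_b\ni b$ with $JI_\cC V\neq0$, where $J=\prod_{S_a\times S_b}I_{a'b'}$. Let $x$ be an unassigned slot. We have $I_{a'b'}\subset I_{xa'}+I_{xb'}$. A set that contains an endpoint of every pair in $S_a\times S_b$ must contain all of $S_a$ or all of $S_b$. Therefore
\[
J\subset\prod_{a'\in S_a}I_{xa'}+\prod_{b'\in S_b}I_{xb'}.
\]
By Proposition \ref{reducedProp}, $J^2I_\cC V\neq0$. So one of the two products does not annihilate $JI_\cC V$, and we can add $x$ to $S_b$ or to $S_a$, respectively.
\end{proof}

\begin{prop}\label{commuteProp}
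There is $T=T(q)\geq q$, which depends only on $q$ and the maps $\phi_j$, so that the following holds. If $\bw$ has weight in $[n-q+M+1,n]$ and $w_a\geq T$ for some $a\geq1$, then $I_{0a}W_{j,Q,\bw}=0$ for all $j$ and all cells $Q$ that meet $\phi_j(E)$.
\end{prop}
\begin{proof}
Let $r\geq M$ be given by Lemma \ref{jetLem}(a) with $m=M$. Put $T_{M+2}=rq$ and $T_k=2T_{k+1}+1$. We prove the following by downward induction on $k\leq M+2$.

\medskip
\noindent\textbf{Claim.} \emph{A colored type with $k$ classes and weight at least $n-q+M+3-k$ is null if some class $S$, not containing the outer slot, has weight at least $T_k$.}
\medskip

The proposition follows from the case $k=2$ and Lemma \ref{splitLem}, with $T=T_2$. If $k=M+2$, then a non-null colored type with $k$ classes and the fewest slots would contradict Lemma \ref{fewLem}.

Now let $k<M+2$, and suppose the claim fails. Choose a counterexample with the fewest slots outside $S$, and then with the fewest slots in $S$. By Lemma \ref{fewLem}, $\#S\leq M$. Let $w$ be the weight of $S$. We keep the outside slots, their weights, and their colors fixed, and vary the number and the weights of the slots in $S$.

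\medskip\noindent\textbf{Balancing.}
Suppose the slots in $S$ have total weight $w$ or $w-1$. Any splitting of $S$ has a part of weight at least $T_{k+1}$. By the claim for $k+1$ and Lemma \ref{splitLem},
\begin{equation}\label{balanced}
I_{aa'}I_\cC W=0\qquad\text{for all }a,a'\in S,
\end{equation}
for every index and every relevant cell.

Fix a scalar $s_b\in\cO$ for each outside slot $b$, and a generator $J$ of the product of the $I_{bb'}$ over outside slots in different classes. For $a\in S$, put $P_a=\prod_b(\tau_a(s_b)-\tau_b(s_b))$. When $S=\{1,\ldots,m\}$ with $m\leq r$, define
\[
F_j^{(m)}=J\,P_1^{r-m}P_1P_2\cdots P_m\,W_j ,
\]
where the slots of $S$ have total weight $w$. By \eqref{balanced}, the extra factors $P_1$ can be moved to any slot of $S$. By \eqref{shift} and \eqref{balanced} at total weight $w-1$, one unit of weight can be moved between two slots of $S$. Thus $F_j^{(m)}\in\cM$ does not depend on how $w$ is distributed, and it is symmetric in the slots of $S$.

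\medskip\noindent\textbf{A formal resonance.}
Apply Lemma \ref{chainRuleLem} to \eqref{approxRel} at a generic point $p$. Use one vector $v_b$ for each outside slot, and $r'\leq r$ vectors of color $S$ with total weight $w$. Apply $JP_1^{r-r'}P_1\cdots P_{r'}$. Terms that merge two colors vanish. Terms that merge outside vectors vanish by minimality. What remains is
\begin{equation}\label{formalRes}
\sum_j\sum_{\pi}F_j^{(\#\pi)}\Big(\big(\partial^\beta\phi_j(p)(v_\beta)\big)_{\beta\in\pi};\ \big(d\phi_j(p)v_b\big)_b\Big)\equiv0,
\end{equation}
where $\pi$ ranges over the partitions of $\{1,\ldots,r'\}$.

Introduce scalar slots $t_1,\ldots,t_{r+1}$. Take the vectors of color $S$ to be coordinate vectors multiplied by $t_1,\ldots,t_{r'-1}$ and by $t_{r'}\cdots t_{r+1}$. Consider
\[
F_j^{(m)}\big(t_{\beta_1}e_{\alpha_1},\ldots,t_{\beta_m}e_{\alpha_m};\ (d\phi_j(p)v_b)_b\big),\qquad t_\beta=\prod_{i\in\beta}t_i,
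\]
where $(\beta_1,\ldots,\beta_m)$ is an ordered partition of $\{1,\ldots,r+1\}$. By \eqref{balanced}, we can move a factor $t_i$ out of any block that has another element. Since $m\leq r$, such moves connect all ordered partitions. Hence the class $G^{(m)}_{j,\alpha}$ of this function does not depend on the partition, and it is symmetric in $\alpha$. All of these classes lie in one $\cO$-module, with $\cO$ acting on $t_1$.

Equation \eqref{formalRes} now says that the derivatives of orders $1,\ldots,r$ of $\sum_jF_j\circ\phi_j$ vanish at $p$, where $F_j$ is the module-valued jet with derivatives $G_{j,\alpha}^{(m)}$. By Lemma \ref{jetLem}(a), $G_{j,\alpha}^{(m)}=0$ for $m\leq M$. Since $d\phi_j$ is onto, Lemma \ref{mergeLem}(a) gives $F_j^{(m)}=0$ for $m\leq M$.

\medskip\noindent\textbf{Removing the commutators.}
Apply $I_\cC$ to this conclusion and use \eqref{balanced}. We obtain $JP_1^rI_\cC W=0$ for all choices of $J$ and $(s_b)$. Each commutator is additive in its scalar, so we can polarize in each $s_b$. This gives $I_\cC^{r+1}W=0$, and hence $I_\cC W=0$ by Proposition \ref{reducedProp}. This holds at the cell of $\phi_j(p)$ for a large set of $p\in E$, which is a contradiction.
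\end{proof}

Combining Proposition \ref{commuteProp} with \eqref{shift}, we can move weight to the outer slot. That is, if $\bw$ has weight in $[n-q+M+2,n]$ and $w_a>T$, then
\begin{equation}\label{transfer}
W_\bw\equiv W_{\bw-e_a+e_0}.
\end{equation}

\subsection{Proof of Theorem \ref{rigidityThm}}
The theorem follows by contradiction from the next statement, with $c=1/(2P)$. (For $d=1$ it is trivial, with $\omega=0$.)

\begin{prop}\label{rigidProp}
There is $P$, depending only on the maps $\phi_j$, so that \eqref{approxRel} implies the following. There are a ball $B$ as in Lemma \ref{jetLem}, a relation $\omega$ on $B$ with $\Vert\omega\Vert\lesssim1$, and a large subset of $E\cap\frac12B$ on which $(u_j-\omega_j)\circ\phi_j=O(\sigma)$ for all $j$.
\end{prop}
\begin{proof}
\textbf{Lowering $n$.}
Take $q=q_0=M+2$ and $T_0=T(q_0)$, and begin with the value of $n$ from Lemma \ref{finiteLem}. Suppose $n>P+MT_0$. We claim that all types of weight $n$, with the trivial coloring, are null. If not, then by Lemma \ref{fewLem} there is a non-null one with at most $M$ inner slots. By \eqref{transfer} we can suppose that its inner weights are at most $T_0$. But then $w_0>P$, so $W_\bw=O(1)$, a contradiction.

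By \eqref{expansion}, the types of weight $n$ are now flat on the part of $G_j$ in cells that meet $\phi_j(E)$. Thus we can replace $n$ by $n-1$ and start again. After a bounded number of steps, we can take $n=P+MT_0$.

\medskip\noindent\textbf{Extracting jets.}
Keep this value of $n$, and repeat the construction with $q=q_1=MT_0+M+3$. Put $T_1=T(q_1)$, and choose $P>r_0T_1+q_1$. Proposition \ref{commuteProp} and \eqref{transfer} apply to the types of weight $P-1$.

Consider those with $m\leq r_0$ inner slots, all of weight at least $T_1$. By \eqref{transfer}, $W_{j,Q,\bw}$ does not depend on these weights. By Proposition \ref{commuteProp} and Lemma \ref{mergeLem}(b),
\[
W_{j,Q,\bw}\equiv\sigma^{-1}J_{j,Q}^{(m)}
\]
for a multilinear form $J_{j,Q}^{(m)}$, which we can take to be symmetric in its inner slots. By \eqref{expansion} with $m=0$, we have $J^{(0)}_{j,Q}=u_j+O(\sigma)$ on $G_j\cap Q$.

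Apply Lemma \ref{chainRuleLem} to \eqref{approxRel}, using up to $r_0$ vectors of weight $T_1$. A degenerate multilinear form has coefficients $O(1)$. So, after shrinking $E$, the jets $J_j$ at $\phi_j(p)$ satisfy $\sum_j\phi_j^*\omega_j=0$ to order $r_0$ at each $p\in E$, with errors $O(\sigma)$. Shrink $E$ into $\frac12B$, for a ball $B$ as in Lemma \ref{jetLem}(b). For each $p\in E$, these jets agree to order $m_0$, up to $O(\sigma)$, with those of some $\omega^p\in\mathcal V$.

\medskip\noindent\textbf{The relation $\omega^p$ is nearly constant.}
Let $\Theta_j(y)$ be the $j$-th component of an element of $\mathcal V$ whose $m_0$-jet at $y$ best fits $J_j$ in the least squares sense. Then $\Theta_j(\phi_j(p))=\omega_j^p+O(\sigma)$ in the norm $\Vert\cdot\Vert_j$. By Lemma \ref{jetLem}(c), there are constant matrices $L_j=O(1)$ with
\[
\Theta_1\circ\phi_1=\sum_{j\geq3}L_j\,\Theta_j\circ\phi_j+O(\sigma)\quad\text{on }E.
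\]
This equation involves only $d-1$ maps, and its coefficients are constant.

Let $\ell$ be a coordinate functional, and let $G_1$ be the set of points whose fiber meets $E$ in a large set. Let $t$ have a Fej\'er distribution at a suitable scale $\gtrsim\sigma^{-1}$, and put $g_t=1_{G_1}e(t\ell\Theta_1)$. For a smooth cutoff $\eta\geq0$ that equals one on $\frac12B$,
\[
\mathbb E_t\int\eta\cdot(g_t\circ\phi_1)\prod_{j\geq3}e(-t\ell L_j\Theta_j\circ\phi_j)\gtrsim1 .
\]
By Theorem \ref{mainThm} for $d-1$ maps, we can replace $g_t$ by its average at scale $N^{-\theta}$, for any fixed $\theta>0$. By Cauchy--Schwarz, the pairs $y,y'\in G_1$ with $\ell\Theta_1(y)-\ell\Theta_1(y')=O(\sigma)$ have measure $\gtrsim N^{-C\theta}$. Since $\theta$ is arbitrary, they form a large set. So we can shrink $E$ to make $\ell\Theta_1\circ\phi_1$ constant up to $O(\sigma)$.

Repeat this for each coordinate of each $\Theta_j$, and let $\omega=\omega^p$ for one remaining point $p$. Then $(u_j-\omega_j)\circ\phi_j=O(\sigma)$ on $E$. Finally, $\Vert\omega\Vert\lesssim1$ by Lemma \ref{jetLem}(c), since $u_j=O(1)$.
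\end{proof}

\section{Multilinear smoothing}\label{smoothSec}
In this section we will prove Theorem \ref{mainThm}. If there is a resonance, then cutoffs of the functions $e(\lambda F_j)$ show that (ii) fails. For the converse we use induction on $d$. The case $d=1$ follows by integrating along the fibers.

Let $d\geq2$. By a telescoping Littlewood--Paley decomposition, we can suppose that all of the $f_j$ have frequency at most $C\lambda$, and that $f_1$ has frequency comparable to $\lambda$. If no exponent $c>0$ works, then there is a sequence $N=\lambda\to\infty$ with $\Vert f_j\Vert_\infty,\Vert\eta\Vert_{C^1}\leq1$ and $|\Lambda_\eta(f)|\gtrsim1$.

Let $K=\lambda^\kappa$, where $\kappa>0$ is a sufficiently small constant. Let $\sigma$ be a dyadic number comparable to $K^{-1/P}$, and let $\rho=\lambda^{-1/3}$. We say that $H(\mu)$ holds if there are a relation $A$ on a ball of radius $\gtrsim1$, with derivatives $O(\lambda)$, and an amplitude $\eta$ supported well inside this ball, together with functions $f_j$, so that
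\begin{equation}\label{Hmu}
|\eta|+\rho|\nabla\eta|\lesssim1,\qquad f_j=O(1),\qquad\nabla f_j-2\pi iA_jf_j=O(\mu),\qquad|\Lambda_\eta(f)|\gtrsim1 .
\end{equation}
Initially $H(\lambda)$ holds with $A=0$. Define
\[
T_hf_j(y)=f_j(y+h)\,e\Big(-\int_y^{y+h}A_j\Big),
\]
where the integral is along the segment.

\subsection{Eliminating one factor}
Let $\ell\leq\lambda^{-1/2}K^3$ with $\mu\ell\leq K^5$, and let $\lambda^{-1/10}\leq L\leq K^{-10}$. We say $f_i$ is \emph{structured} at scale $L$ if for each dyadic cube $I$ of side $L$ there are a subspace $H_I$ and a vector $\zeta_I$ so that
\[
T_hf_i=e(\zeta_I\cdot h)f_i+O(|h|/\ell+\lambda^{-c})\quad\text{on }I,\qquad h\in H_I,\ |h|\leq\ell .
\]
Every function is structured with $H_I=0$.

\begin{lem}\label{CSLem}
Suppose that \eqref{Hmu} holds and that $f_i$ is structured at scale $L$. Let $j\neq i$. There are $\ell'\gtrsim\ell$ and $L'=L^C$ so that, provided $L'\geq\lambda^{-1/10}$, the following holds. Put $\Sigma(p)=d\phi_i(p)^{-1}H_I$, where $\phi_i(p)\in I$. For a large set of $p$, and a large fraction of the pairs $v,v'\in\Sigma(p)$ of length at most $\ell'$,
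\begin{equation}\label{bigAvg}
\big|\avg_{I'}\,T_hf_j\,\overline{T_{h'}f_j}\big|\gtrsim1,\qquad h=d\phi_j(p)v,\quad h'=d\phi_j(p)v',
\end{equation}
where $I'$ is the dyadic cube of side $L'$ that contains $\phi_j(p)$.
\end{lem}
\begin{proof}
Use a smooth partition of unity into boxes of side $L^2$. Discard the boxes whose image under $\phi_i$ meets two cubes $I$. On each remaining box, freeze $\Sigma$ and the derivatives $d\phi_k$, and write $h_k=d\phi_kv$. Since $\sum_k\phi_k^*A_k=0$, for $v\in\Sigma$ with $|v|\leq\ell'$ we have
\[
\prod_kf_k(\phi_k(p+v))=\prod_kT_{h_k}f_k(\phi_k(p))+O(\lambda\ell^3+K^6L^2).
\]
The first error comes from replacing the curves $\phi_k(p+tv)$ by chords, and the second from freezing. Translation by $v$ has a negligible effect on the amplitude. If $\ell'/\ell$ is small enough, then we can replace $T_{h_i}f_i$ by $e(\zeta_I\cdot h_i)f_i$.

Average in $v$, and use Cauchy--Schwarz to remove $\eta$ and $f_i$. The result is an average, over boxes and pairs $v,v'$, of integrals of
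\[
\prod_{k\neq i}\big(T_{h_k}f_k\,\overline{T_{h_k'}f_k}\big)\circ\phi_k
\]
against amplitudes of $C^1$ norm $O(L^{-2})$. By the induction hypothesis, we can replace the $j$-th factor by its averages over the cubes $I'$. The total error is $O(L^{-C}(L')^c)$, which is negligible if $L'$ is a sufficiently high power of $L$. Now bound the other factors trivially.
\end{proof}

\subsection{Improving the frequency localization}
\begin{lem}\label{iterateLem}
If $H(\mu)$ holds and $\lambda^{1/2}K^2\leq\mu\leq\lambda$, then $H(\mu\sigma)$ holds, with $A$ replaced by $A+\mu\omega$ for a relation $\omega$ with $\Vert\omega\Vert\lesssim1$. For the initial data we also have $\Vert\omega\Vert\gtrsim1$.
\end{lem}
\begin{proof}
Let $\ell=K/\mu$, so that $\lambda\ell^2\leq K^{-2}$ and $T_hT_{h'}=T_{h+h'}+O(K^{-2})$ for $|h|,|h'|\leq C\ell$. Below, $\ell$ will be reduced a bounded number of times, each time by a factor that is $O(1)$.

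\medskip\noindent\textbf{Transferring structure from $f_i$ to $f_j$.}
Suppose $f_i$ is structured. Define the dual function $F$ by requiring that the form equal $\int g\overline F$ when $f_j$ is replaced by $g$. Differentiating under the integral shows that $F$ obeys the same bounds as $f_j$. By Cauchy--Schwarz, \eqref{Hmu} holds with $F$ in place of $f_j$. Apply Lemma \ref{CSLem}. For a large union of cubes $I'$, choose a point $p$ over $I'$ at which \eqref{bigAvg} holds, and let $H=d\phi_j(p)\Sigma(p)$. We will choose $p$ so that the nonzero singular values of $d\phi_j|_{\Sigma(p)}$ are $\gtrsim1$.

Let $\psi\geq0$ be a smooth bump function that equals one on the ball of radius $C$, and define
\[
\Pi_\zeta F=\ell^{-\dim H}\int_He(-\zeta\cdot h)\,\psi(h/\ell)\,T_hF\,dh,\qquad\zeta\in H .
\]
The function $\zeta\mapsto\ell^{\dim H}\avg_{I'}|\Pi_\zeta F|^2$ has integral $O(1)$. Up to a negligible error, its Fourier transform is the autocorrelation of $\psi$ at $h/\ell$, multiplied by $\avg_{I'}T_hF\,\overline F$. By \eqref{bigAvg} and Plancherel's theorem, there is $\zeta_{I'}$ with $\avg_{I'}|\Pi_{\zeta_{I'}}F|^2\gtrsim1$.

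Replace $f_j$ by $\sum_{I'}\chi_{I'}\Pi_{\zeta_{I'}}^*\Pi_{\zeta_{I'}}F$, where $\chi_{I'}$ is a smooth cutoff supported in $I'$ and equal to one on most of it. The pairing of this function with $F$ is $\gtrsim1$, so \eqref{Hmu} is preserved. The new $f_j$ is structured at scale $L'$, with $H_{I'}=H$.

\medskip\noindent\textbf{Obtaining structure in all directions.}
Start with $i=1$ and $H_I=0$, and transfer structure back and forth between $f_1$ and $f_2$. The points chosen at successive steps form a chain, after being moved by $O(L)$, which is harmless. The spaces $\Sigma$ are then the spaces $T_l$ of \eqref{Tl}.

We keep the chains generic as follows. Call a partial chain good if the product of the relevant nonzero minors has mean square $\gtrsim1$ over its continuations. The points that do not extend a good chain to a good chain form an avoidable set, and at each step we choose $p$ from a large set. By Lemma \ref{chainLem}, after at most $2D+1$ steps one of the two functions is structured with $H_I$ equal to the whole space. One further transfer to each of the other functions makes all of them fully structured. The number of steps is bounded, so all scales are at least $\lambda^{-1/10}$ if $\kappa$ is small.

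Integrating by parts in the definition of $\Pi_\zeta$, we now have
\begin{equation}\label{localFreq}
\nabla f_j-2\pi i(A_j+\zeta_j)f_j=O(1/\ell)=O(\mu/K),
\end{equation}
where $\zeta_j$ is constant on dyadic cubes of side between $\lambda^{-1/10}$ and $K^{-10}$. Comparing with \eqref{Hmu} at a point of the cube where $|f_j|\gtrsim1$, we see that $\zeta_j=O(\mu)$. Cubes with no such point can be discarded.

For the initial data we make one modification. Let $\mathsf P$ be a smooth real multiplier, supported at frequencies comparable to $\lambda$, with $\mathsf Pf_1=f_1$. Whenever $f_1$ is replaced, we use $\mathsf P^2F$ in place of $F$ and then apply $\mathsf P^2$ to the new function. This preserves \eqref{Hmu}. It also preserves the structure, since $\mathsf P$ acts at the much smaller scale $1/\lambda$. Thus $f_1$ continues to have frequency comparable to $\lambda$, and \eqref{localFreq} gives $|\zeta_1|\gtrsim\lambda$ on the remaining cubes.

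\medskip\noindent\textbf{Applying rigidity.}
Let $\Phi=\prod_jf_j\circ\phi_j$. There is a large set $E$ on which a smooth average of $\Phi$, at a scale $\gtrsim\rho$ and $\leq\rho$, has size $\gtrsim1$. We can suppose that the points of $E$ map well inside the cubes. By \eqref{localFreq},
\[
\nabla\Phi=2\pi i\Big(\sum_j\phi_j^*\zeta_j\Big)\Phi+O(\mu/K).
\]
Taking averages, we obtain $\sum_j\phi_j^*\zeta_j=O(\mu/K+1/\rho+\mu\rho)=O(\mu/K)$ on $E$.

Apply Proposition \ref{rigidProp} to $u_j=\zeta_j/\mu$. It gives a relation $\omega$ and a large set $E'\subset E$ over which $\zeta_j=\mu\omega_j+O(\mu\sigma)$. This persists on the cubes that meet $\phi_j(E')$. Discard all other cubes, and let the new amplitude be the smooth average of $1_{E'}$ multiplied by a suitable phase. Then $H(\mu\sigma)$ holds. For the initial data, $|\zeta_1|\gtrsim\lambda$ gives $\Vert\omega\Vert\gtrsim1$.
\end{proof}

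\subsection{Proof of Theorem \ref{mainThm}}
Apply Lemma \ref{iterateLem} a bounded number of times. We obtain $H(\mu)$ with $\mu=\lambda^{1/2}K^2$ and $A=\lambda\omega+O(\lambda\sigma)$ in $C^1$, where $\Vert\omega\Vert\gtrsim1$. Let $i\neq j$ be the indices given by Lemma \ref{jetLem}(c) for $\omega$. Apply Lemma \ref{CSLem} with $\ell=\lambda^{-1/2}K^3$, $L=K^{-10}$, and $H_I=0$, so that $\Sigma=\ker d\phi_i$.

By Lemma \ref{jetLem}(c), we can choose $p,v,v'$ so that \eqref{bigAvg} holds, and so that the covector $\xi=dA_j(\phi_j(p))(h-h',\cdot)$ satisfies $|\xi|\gtrsim\lambda\ell$. Let $g=T_hf_j\,\overline{T_{h'}f_j}$. Differentiating and using \eqref{Hmu}, we find that on $I'$,
\[
\nabla g=2\pi i\,\xi g+O(\mu+\lambda\ell^2+\lambda\ell L').
\]
Average over $I'$. Since $\avg_{I'}\nabla g=O(1/L')$, we obtain
\[
|\avg_{I'}g|\lesssim\frac{\mu+1/L'}{\lambda\ell}+\ell+L'\lesssim K^{-1}.
\]
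This contradicts \eqref{bigAvg}. The induction is complete, and Theorems \ref{mainThm} and \ref{rigidityThm} follow.\qed

\end{document}
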